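\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ctr}{\operatorname{ctr}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\begin{center}
\LARGE PERTURBATIONS OF CONDITIONAL EXPECTATIONS\\
IN FINITE VON NEUMANN ALGEBRAS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\bigskip

\begin{abstract}
We prove the inequalities
\[
\|\Phi^2-\Phi\|_{\infty,2}/3\le \inf_{\cl P}\|\Phi-\bb E_{\cl P}\|_{\infty,2}
\le \delta\bigl(\|\Phi^2-\Phi\|_{\infty,2}\bigr).
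\]
Here $\Phi$ is a unital trace preserving completely positive map on an
arbitrary tracial von Neumann algebra $\cl N$, the infimum is over the
von Neumann subalgebras of $\cl N$, $\|\cdot\|_{\infty,2}$ is the norm of a map
from $\cl N$ to $L^2(\cl N)$, and $\delta$ is a universal function which tends
to $0$ at $0$. Thus an almost idempotent map is always close to a conditional
expectation. It follows that, in any tracial ultraproduct, the relative
commutant of a separable subalgebra is an ultraproduct of subalgebras exactly
when the subalgebra has weak spectral gap. This carries a theorem of Alekseev,
Liu and Thom from matrix algebras to all type $II_1$ factors. As an
application, the tensor powers of $L(\bb F_\infty)$ have pairwise
non-isomorphic ultrapowers.
\end{abstract}

\section{Introduction}\label{sec1}

\indent

This paper concerns the perturbation theory of subalgebras of a von Neumann
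algebra $\cl N$ with a faithful normal tracial state. For a bounded linear map
$\phi$ on $\cl N$ put
\begin{equation}\label{eq1.1}
\|\phi\|_{\infty,2}=\sup\{\|\phi(x)\|_2\colon\ \|x\|\le1\}.
\end{equation}
Applied to differences of conditional expectations, this norm gives a metric on
subalgebras whose study goes back to Christensen, \cite{Ch}. Sinclair and Smith,
\cite{SS}, described the pairs of masas which are close in this metric, and
showed that a unitary which moves a masa only slightly lies near its
normalizer. The description was extended to general subalgebras in \cite{PSS},
and the question on strong singularity left open in \cite{SS} was answered in
\cite{SSWW}.

In these perturbation theorems a subalgebra is present from the start, and the
proofs average over its unitary group. We consider the prior question of
whether approximate data produce a subalgebra at all. A unital trace preserving
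completely positive map $\Phi$ is a conditional expectation if and only if
$\Phi^2=\Phi$. Our main result (Theorem~\ref{thm6.2}) says that this criterion
is stable: for each $\delta>0$ there is an $\vp>0$, independent of $\cl N$, such
that
\begin{equation}\label{eq1.2}
\|\Phi^2-\Phi\|_{\infty,2}\le\vp\quad\Longrightarrow\quad
\|\Phi-\bb E_{\cl P}\|_{\infty,2}\le\delta
\end{equation}
for some von Neumann subalgebra $\cl P\subseteq\cl N$. No amenability or
separability is assumed, and $\cl P$ lies in $\cl N$ itself rather than in an
amplification. The proof uses ultraproducts and gives no explicit relation
between $\vp$ and $\delta$.

The closest earlier theorem is due to Alekseev, Liu and Thom, \cite{ALT}. A
subalgebra of a tracial ultraproduct $\prod_\omega\cl N_n$ is \emph{internal} if
it has the form $\prod_\omega\cl P_n$ for subalgebras $\cl P_n\subseteq\cl N_n$.
They proved that, when the $\cl N_n$ are matrix algebras, the relative commutant
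of a finite set of unitaries with spectral gap is internal. Together with
\cite{Th}, this gave the existence of non-hyperlinear groups. A combinatorial
forerunner is Kun's decomposition of sofic approximations of Kazhdan groups into
expanders, \cite{Ku}. From (\ref{eq1.2}) we obtain, for arbitrary $\cl N_n$ and
separable $\cl B\subseteq\prod_\omega\cl N_n$, that
\begin{equation}\label{eq1.3}
\cl B'\cap\prod\nolimits_\omega\cl N_n\text{ is internal}\quad\Longleftrightarrow\quad
\cl B\text{ has weak spectral gap}
\end{equation}
(Theorem~\ref{thm6.3}). The argument is independent of \cite{ALT}. It shows that
commutation with a property (T) subalgebra in an ultraproduct of type $II_1$
factors always lifts to exact commutation in the factors
(Corollary~\ref{cor6.4}). Rigidity theorems for a factor can then be applied to
its ultrapower, and we illustrate this in Corollary~\ref{cor6.5}.

There are related results in other settings. Kitaev, \cite{Ki}, studied maps on
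matrix algebras which are almost idempotent in the completely bounded norm. He
proved that they factor approximately through a finite dimensional
$C^*$-algebra, and asked about approximation by idempotent channels. In the
trace norm, Alekseev and Thom, \cite{AT}, established the stability of
approximate homomorphisms defined on matrix algebras or on the hyperfinite
factor.

The algebra $\cl P$ in (\ref{eq1.2}) may be diffuse and non-amenable, so it
cannot be assembled from finite dimensional pieces. We obtain it all at once
from a variational problem. On $\cl N\overline\otimes B(\ell^2)$ we introduce a
double well energy, of Ginzburg--Landau type, which is small on projections that
are almost fixed by $\Phi$. Near such a projection the energy is almost flat in
the directions of the algebra being sought, and steep in the others. We minimize
in the steep directions and \emph{maximize} in the flat ones. Maximality bounds
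the small eigenvalues of a Hessian above by $0$, while complete positivity
bounds those of a closely related operator below by $0$. The two bounds force
the latter eigenvalues to vanish exactly, and the resulting kernel is the
$L^2$-space of a von Neumann algebra. The tools taken from elsewhere are the
noncommutative Grothendieck inequality, \cite{Ha}, Connes' method of integrating
over spectral projections, \cite{Co}, Ekeland's principle, \cite{Ek}, and the
Moreau envelope, \cite{Mo}, which we differentiate in the manner of Danskin,
\cite{Da}.

The essential steps are Proposition~\ref{pro3.1}, Proposition~\ref{pro4.3} and
Theorem~\ref{thm5.2}. The first converts the hypothesis into an operator norm
estimate on $L^2(\cl N)$, the second solves the variational problem, and the
third produces the kernel. The last section can be read directly after the
statements of Propositions~\ref{pro3.1} and \ref{pro5.3}.

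\section{Preliminaries}\label{sec2}

\indent

A \emph{tracial algebra} is a von Neumann algebra with a faithful normal tracial
state $\tr$. Subalgebras are von Neumann subalgebras with the same unit, and
$\bb E_{\cl P}$ is the trace preserving conditional expectation onto $\cl P$. We
use two standard facts without comment. A unital trace preserving completely
positive idempotent on a tracial algebra is the expectation onto a subalgebra. A
Lipschitz function on $\bb R$ acts on self-adjoint operators with the same
Lipschitz constant for $\|\cdot\|_2$.

Let $\cl M$ have a faithful normal semifinite trace $\Tr$. Left and right
multiplication by $x$ on $L^2(\cl M)$ are written $\ell(x)$ and $r(x)$. We call a
map $T$ on $\cl M$ \emph{symmetric} if it is normal and completely positive,
$T(1)\le1$, and $\Tr(T(x)y)=\Tr(xT(y))$ for $x,y\ge0$. Such a map is contractive
on $\cl M$, $L^1(\cl M)$ and $L^2(\cl M)$, and is self-adjoint on the last of
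these. The norm of a map, without subscripts, is always its norm on
$L^2(\cl M)$. We put
\begin{equation}\label{eq2.1}
D(x)=D_T(x)=\langle(1-T)x,x\rangle,\qquad x\in L^2(\cl M),
\end{equation}
so that $\|(1-T)x\|_2^2\le2D(x)$ and $D(x^*)=D(x)$. The first lemma is well
known; part (iii) is the argument of \cite{Co}.

\begin{lem}\label{lem2.1}
Let $T$ be symmetric, $y\in\cl M$ and $\eta\in L^2(\cl M)$.
\begin{itemize}
\item[\rm (i)] Both $\|T(y\eta)-T(y)\eta\|_2$ and $\|T(\eta y)-\eta T(y)\|_2$ are
at most $3\|y\|D(\eta)^{1/2}$.
\item[\rm (ii)] $D(|\eta|)+D(|\eta^*|)\le2D(\eta)$.
\item[\rm (iii)] If $\eta=\eta^*$ and $f_u=1_{(\sqrt u,\infty)}(\eta)$, then
$\int_0^\infty D(f_u)\,du\le2\|\eta\|_2D(\eta)^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We may take $\eta$ bounded. The Schwarz inequality for $2\times2$ matrices
gives
\[
\|T(y\eta)-T(y)T(\eta)\|_2^2\le\|y\|^2\Tr\bigl(T(\eta^*\eta)-T(\eta)^*T(\eta)\bigr)
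\le2\|y\|^2D(\eta).
\]
Now use $\|T(\eta)-\eta\|_2^2\le2D(\eta)$, and take adjoints for the second
estimate.

(ii) The matrices
$X_\pm=\left(\begin{smallmatrix}|\eta^*|&\pm\eta\\ \pm\eta^*&|\eta|\end{smallmatrix}\right)$
are positive, and the assertion is $\langle T(X_+),X_-\rangle\ge0$.

(iii) By approximation, let $\eta=\sum_is_ie_i$ have finite spectrum, with
$s_0=0$ and $\sum_ie_i=1$. For $i\ne j$ put $m_{ij}=\Tr(T(e_i)e_j)$, and then add
$\Tr(e_i(1-T(1)))$ to $m_{i0}$ and $m_{0i}$. We have $\sum_{j\ne i}m_{ij}\le\Tr(e_i)$
for $i\ne0$, and
\[
D(\psi(\eta))=\tfrac12\sum_{i\ne j}m_{ij}|\psi(s_i)-\psi(s_j)|^2
\]
whenever $\psi(0)=0$. The integral is therefore at most
$\frac12\sum m_{ij}|s_i-s_j|(|s_i|+|s_j|)$, and the Cauchy--Schwarz inequality
applies.
\end{proof}

Much of the paper deals with a sequence of symmetric maps $T_n$ on algebras
$\cl M_n$. We fix a free ultrafilter $\cl U$ on $\bb N$ and usually suppress $n$.
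The symbol $o(1)$ refers to the limit along $\cl U$, and assertions about a single
$n$ are made for $\cl U$-almost all $n$. An $o(1)$ estimate which holds for every
sequence of choices holds uniformly over those choices. The letter $C$ denotes
constants independent of $n$.

Let $\cl H$ be the Hilbert space ultraproduct of the $L^2(\cl M_n)$. A bounded
sequence of operators acts on $\cl H$, with norm equal to the limit of the norms.
Let $e$ be the projection of $\cl H$ onto $\ker(1-T)$, and let $\cl C$ be the
$C^*$-algebra of bounded sequences $x=(x_n)$, $x_n\in\cl M_n$, for which $\ell(x)$
commutes with $e$. Then
\begin{equation}\label{eq2.2}
\sigma(x)=\ell(x)|_{e\cl H},\qquad x\in\cl C,
\end{equation}
is a representation of $\cl C$. Since $e$ commutes with $\eta\mapsto\eta^*$,
statements about $\ell(x)$ and $e$ have counterparts for $r(x^*)$ and $e$.

\begin{lem}\label{lem2.2}
\begin{itemize}
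\item[\rm (i)] If $\eta\in e\cl H$, then $|\eta^*|\in e\cl H$ and
$T(x\eta)=T(x)\eta$ for each bounded sequence $x$. A self-adjoint $x$ belongs to
$\cl C$ if and only if $\ell(T(x)-x)e=0$.
\item[\rm (ii)] If $y=y^*\in\cl C$ and $t$ is in the spectrum of $\sigma(y)$, then
there are non-zero projections $f=f_n$ of finite trace with
\begin{equation}\label{eq2.3}
D(f)+\|(y-t)f\|_2^2=o(1)\Tr(f).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from Lemma~\ref{lem2.1} (i) and (ii). For (ii), take $\kappa>0$
and a unit vector $\eta\in e\cl H$ with $\|(y-t)\eta\|<\kappa$. Replacing $\eta$ by
$|\eta^*|$, we may suppose that the $\eta_n$ are positive unit vectors. Their
spectral projections satisfy $\int\Tr(f_u)\,du=1$,
$\int\|(y-t)f_u\|_2^2\,du<\kappa^2$ and $\int D(f_u)\,du=o(1)$. Hence the infimum
over $f$ of $(D(f)+\|(y-t)f\|_2^2)/\Tr(f)$ has limit at most $\kappa^2$, for every
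$\kappa$.
\end{proof}

All our variational problems are posed on the set
\begin{equation}\label{eq2.4}
K=\{x\in\cl M\cap L^1(\cl M)\colon\ x=x^*,\ \|x\|\le6\},
\end{equation}
which is complete for $\|\cdot\|_1$. We say that $y\in K$ is a
\emph{$\gamma$-minimizer} of $F\colon K\to\bb R$ if
\begin{equation}\label{eq2.5}
F(x)\ge F(y)-\gamma\|x-y\|_1,\qquad x\in K.
\end{equation}
If $F$ is continuous and bounded below, $\gamma>0$ and $y_0\in K$, then Ekeland's
principle, \cite{Ek}, provides a $\gamma$-minimizer $y$ with $F(y)\le F(y_0)$ and
$\gamma\|y-y_0\|_1\le F(y_0)-\inf F$.

\begin{lem}\label{lem2.3}
Let $S$ be symmetric, $h=h^*\in\cl M$, and let $V$ be a real polynomial with
$V(0)=V'(0)=0$ and $\operatorname{sgn}(t)V'(t)>\|h\|+\gamma$ for $2\le|t|\le6$. Let
$y$ be a $\gamma$-minimizer of
\[
F(x)=\tfrac12D_S(x)+\Tr(V(x))-\Tr(hx).
\]
\begin{itemize}
\item[\rm (i)] $\|y\|\le2$ and $\|y-S(y)+V'(y)-h\|\le\gamma$.
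\item[\rm (ii)] Let $|t|\le2$, $|s|\le4$, and let $f\ne0$ be a projection of finite
trace with $\|(y-t)f\|_2\le\kappa\|f\|_2$. Then, with $C$ depending only on $V$,
\begin{equation}\label{eq2.6}
V(t+s)-V(t)-sV'(t)+\frac{s^2D_S(f)}{2\Tr(f)}\ge-2\gamma|s|-C\kappa.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
The gradient of $F$ at $y$ is $g=y-S(y)+V'(y)-h$. Suppose that $R=\|y\|>2$ lies in
the spectrum of $y$; the case of $-R$ is the same. If $f$ is the spectral
projection of $y$ for a short interval ending at $R$, then $y-uf\in K$ for small
$u>0$, so $\Tr(gf)\le\gamma\Tr(f)$. Since $\|S(y)\|\le R$, shrinking the interval
gives $V'(R)\le\|h\|+\gamma$, a contradiction. Thus $\|y\|\le2$. Every
self-adjoint direction in $\cl M\cap L^1(\cl M)$ is now available, so
$\|g\|\le\gamma$.

In (ii) we have $y+sf\in K$, and
\[
F(y+sf)-F(y)=s\Tr(gf)+\tfrac12s^2D_S(f)+\int_0^s\Tr\bigl((V'(y+uf)-V'(y))f\bigr)\,du.
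\]
As $(y+uf-t-u)f=(y-t)f$, the number $\Tr(V'(y+uf)f)$ differs from
$V'(t+u)\Tr(f)$ by at most $C\kappa\Tr(f)$. Now (\ref{eq2.6}) follows from
(\ref{eq2.5}) and (i).
\end{proof}

The last lemma of this section lets us fit a subalgebra into a slightly smaller
corner.

\begin{lem}\label{lem2.4}
Let $\cl P\subseteq\cl F$ be tracial algebras, $h\in\cl F$ a projection and $j\ge2$
an integer. There are projections $g_1\in\cl P$ and $g_2\in\cl P'\cap\cl F$ such that
$g_1g_2\precsim h$ in $\cl F$ and
\begin{equation}\label{eq2.7}
\tr(1-g_1g_2)\le4/j+j^2\tr(1-h).
\end{equation}
\end{lem}

\begin{proof}
Let $\cl Z$ be the center of $\cl F$ and $\ctr$ its center-valued trace. Define
central projections $z\in\cl P$ and $c_0\in\cl Z$ by requiring that $\cl P(1-z)$ be
the sum of the type $I_i$ summands of $\cl P$ with $i\le j$, and $\cl F(1-c_0)$ the
sum of the type $I_i$ summands of $\cl F$ with $i<j^2$. Choose a projection
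$d_1\in\cl Pz$ whose center-valued trace in $\cl P$ lies between $z/j$ and $2z/j$.
Then $\ctr(z)/j\le\ctr(d_1)\le2/j$.

Put $\cl D=(\cl P'\cap\cl F)(1-z)c_0$. We claim that each non-zero projection
$c\in\cl D$ dominates a non-zero projection of $\cl D$ with $\ctr\le1/j$. If
$c\cl Dc\ne\cl Zc$, then $c$ is the sum of two projections of $\cl D$ whose central
supports in $\cl F$ overlap. Cutting one of them by a projection of $\cl Z$ gives a
non-zero projection with $\ctr\le\ctr(c)/2$. By repeating this, we either prove
the claim or reach the case $c\cl Dc=\cl Zc$. There we may suppose that $\cl Pc$
is of type $I_i$ with $i\le j$. Its center lies in $\cl Zc$, so
$c\cl Fc\cong M_i(\bb C)\otimes\cl Zc$. Thus $c$ is a sum of $i$ abelian projections
under $c_0$, and $\ctr(c)\le i/j^2\le1/j$.

Let $d_2\in\cl D$ be a maximal projection with $\ctr(d_2)\le2/j$. By the claim,
$d_2$ agrees with $(1-z)c_0$ wherever $\ctr(d_2)<1/j$. Hence
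$\ctr(d_1+d_2)\ge c_0/j$. Let $c_1=1_{[0,1/j^2]}(\ctr(1-h))$, $g_1=1-d_1$ and
$g_2=(1-d_2)c_1$. Then (\ref{eq2.7}) holds. On $c_0c_1$ we have
$\ctr(g_1g_2)\le1-1/j\le\ctr(h)$, while $h\ge(1-c_0)c_1$. Thus $g_1g_2\precsim h$.
\end{proof}

\section{Estimates on $L^2(\cl N)$}\label{sec3}

\indent

For a symmetric map $\Phi$ on a tracial algebra, define
\begin{equation}\label{eq3.1}
\dft(\Phi)=\|\Phi^2-\Phi\|_{\infty,2}+\tr(1-\Phi(1)).
\end{equation}
This quantity does not detect the behavior of $\Phi$ on a corner of small trace.
We first remove such a corner, in a way which leaves a map that is almost
idempotent as a Hilbert space operator. Here and later we use the double well
\begin{equation}\label{eq3.2}
W(t)=\tfrac12t^2(1-t)^2,\qquad W'(t)=t\varphi(t),\qquad\varphi(t)=(t-1)(2t-1).
\end{equation}

\begin{pro}\label{pro3.1}
Let $\Phi=\Phi_n$ be symmetric maps on tracial algebras $\cl N=\cl N_n$ with
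$\dft(\Phi)=o(1)$. There are symmetric maps $T=T_n$ on $\cl N$ such that
$\|T-\Phi\|_{\infty,2}=o(1)$ and
\begin{equation}\label{eq3.3}
\theta:=\|T^2-T\|+\tr(1-T(1))=o(1).
\end{equation}
\end{pro}

\begin{proof}
In this proof $e$, $\cl C$ and $\sigma$ are those associated with $\Phi$. Put
$\Omega=\Phi^2-\Phi$ and $\vp=\dft(\Phi)+1/n$. The noncommutative Grothendieck
inequality for normal maps, \cite{Ha}, gives normal states $\psi_1,\psi_2$ with
\[
\|\Omega(x)\|_2^2\le\vp^2(\psi_1(x^*x)+\psi_2(xx^*)),\qquad x\in\cl N.
\]
Let $b$ be the spectral projection of the density of $\psi_1+\psi_2$ for
$(1/\vp,\infty)$. Then $\tr(b)\le2\vp$, and $\|\Omega(x)\|_2^2\le2\vp\|x\|_2^2$ on
$(1-b)\cl N(1-b)$. Consequently
\begin{equation}\label{eq3.4}
\Omega\eta=0\quad\text{whenever }\eta\in\cl H\text{ and }b\eta=\eta b=0.
\end{equation}

With $s=\vp^{1/3}$, define
\[
g=\sum_{j\ge0}(1+s)^{-j}\Phi^j(b),\qquad a=g(s+g)^{-1},\qquad c=1-a.
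\]
Then $\tr(a)\le\tr(g)/s\le4s$. Since $g\ge b$, we have $bcb\le s$, and so
$\|cb\|=o(1)$. Also $\Phi(g)\le(1+s)g$. The function $t/(s+t)$ is operator
monotone and operator concave, so Jensen's inequality gives $\Phi(a)\le(1+s)a$.
Thus $\ell(a-\Phi(a))\ge0$ on $\cl H$. For $\eta\in e\cl H$, Lemma~\ref{lem2.2} (i)
gives
$\langle\Phi(a)\eta,\eta\rangle=\langle\Phi(a\eta),\eta\rangle=\langle a\eta,\eta\rangle$.
Hence $\ell(a-\Phi(a))e=0$, and $c\in\cl C$.

We claim that $\Phi(cyc)\in\cl C$ for every bounded self-adjoint sequence $y$. Let
$\eta\in e\cl H$ and $\zeta=|(c\eta)^*|$. Then $c\eta$ and $\zeta$ lie in $e\cl H$,
and $\zeta b=0$. Repeated use of Lemma~\ref{lem2.2} (i), followed by
(\ref{eq3.4}), gives
\[
\|\Omega(cyc)\eta\|=\|\Omega(cy)c\eta\|=\|\Omega(cy)\zeta\|=\|\Omega(cy\zeta)\|=0,
\]
which proves the claim.

Consider the symmetric map $S(x)=c\Phi(cxc)c$ and the function
$F(x)=\frac12D_S(x)+2\tr(W(x))$. We have $F\ge0$ and $F(1)=o(1)$. Ekeland's
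principle gives an $o(1)$-minimizer $y$ with $\|y-1\|_1=o(1)$. By
Lemma~\ref{lem2.3} (i), $\|y\|\le2$ and, in operator norm,
\begin{equation}\label{eq3.5}
\tfrac12+\tfrac12(2y-1)^3=y+2W'(y)=c\Phi(cyc)c+o(1).
\end{equation}
The polynomial on the left is strictly increasing, so $y\in\cl C$.

Suppose that $1/2$ is in the spectrum of $\sigma(y)$. Take $f$ from
Lemma~\ref{lem2.2} (ii) and let $\eta=f/\|f\|_2\in e\cl H$. Equation (\ref{eq3.5})
gives $1/2\le2\|c\eta\|^2$. Since $c\eta c\in e\cl H$,
\[
\langle S\eta,\eta\rangle=\|c\eta c\|^2=\lim_{\cl U}\frac{\tr((fc^2f)^2)}{\tr(f)}
\ge\|c\eta\|^4\ge\frac1{16}.
\]
But (\ref{eq2.6}), with $V=2W$ and $t=1/2$, says that
$u^4\ge\frac12u^2\langle S\eta,\eta\rangle$ for $|u|\le4$. This is false for small
$u$.

It follows that the projection $\pi=1_{(1/2,\infty)}(\sigma(y))$ equals
$\sigma(\chi(y))$ for a continuous $\chi\colon\bb R\to[0,1]$ with $\chi(1)=1$.
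Compressing (\ref{eq3.5}) by $\pi$ gives $\pi\sigma(c)^2\pi\ge\pi/4$, so the
spectrum of $\sigma(c)\pi\sigma(c)$ lies in $\{0\}\cup[1/4,1]$. Put
\[
d=\min(1,4c\chi(y)c),\qquad T(x)=d\Phi(dxd)d.
\]
Then $d\in\cl C$, $\sigma(d)$ is a projection, $\|db\|=o(1)$ and
$\|1-d\|_2=o(1)$. The last estimate shows that $\|T-\Phi\|_{\infty,2}=o(1)$. The
operator $\Delta=\ell(d)r(d)$ commutes with $e$, and $\Omega\Delta=0$ by
(\ref{eq3.4}). Thus $\Phi\Delta=e\Phi\Delta=e\Delta$, and
$T=\Delta\Phi\Delta=\Delta^2e$ is a projection on $\cl H$. This proves
(\ref{eq3.3}).
\end{proof}

From here to the end of Section~\ref{sec5}, $T=T_n$ are symmetric maps on
$\cl N=\cl N_n$ which satisfy (\ref{eq3.3}). We put
$\cl M=\cl N\overline\otimes B(\ell^2)$, with the trace for which
$p_0=1\otimes e_{11}$ has trace 1, and we write $T$ also for
$T\otimes\mathrm{id}$. This does not alter $\|T^2-T\|$. Thus $T=e$ on $\cl H$, and
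Lemma~\ref{lem2.2} (i) shows that
\begin{equation}\label{eq3.6}
T(x)\in\cl C\ \text{ for all bounded }x,\qquad
\sigma(T(x))=\sigma(x)\ \text{ for }x\in\cl C.
\end{equation}
Let $\rho\colon L^1(\cl M)\to L^1(\cl N)$ be the partial trace,
$\rho(x)=\sum_ix_{ii}$. It recognizes the almost fixed projections which are
almost equivalent to $p_0$.

\begin{lem}\label{lem3.2}
Let $f\in\cl M$ be projections of finite trace with $D(f)=o(1)$ and
$\|\rho(f)-1\|_1=o(1)$. Then there are partial isometries $w\in f\cl Mp_0$ with
$\Tr(w^*w)=1-o(1)$ and $D(w)=o(1)$.
\end{lem}

\begin{proof}
Let $h=f\oplus p_0$ and $\cl G=\prod_{\cl U}hM_2(\cl M)h$. By Lemma~\ref{lem2.1} (i)
and (\ref{eq3.3}), $T$ induces on $\cl G$ the expectation onto a subalgebra $\cl Q$
containing $f\oplus0$ and $0\oplus p_0$. It is enough to show that these
projections are equivalent in $\cl Q$, and then to lift a partial isometry. If
they are not, there is a central self-adjoint contraction $z=z'\oplus z''$ in
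$\cl Q$ with $\kappa=\Tr(z')-\Tr(z'')>0$.

Let $d=1_{[0,2]}(\rho(f))$, $a_i=f(d\otimes e_{i1})$ and $x=\sum_i\zeta_ia_i$, where
the $\zeta_i$ are independent and uniformly distributed on the unit circle. The
mean values of $xx^*$ and $x^*x$ are
\[
\sum a_ia_i^*=f(d\otimes1)f,\qquad\sum a_i^*a_i=d\rho(f)\otimes e_{11},
\]
and these are within $o(1)$ of $f$ and $p_0$ in $\|\cdot\|_1$. The mean of $D(x)$
is $D(f(d\otimes1))=o(1)$. The mean of $\|x\|_4^4$ is at most
$\|\sum a_ia_i^*\|_2^2+\|\sum a_i^*a_i\|_2^2\le6$. If $R=R_n$ tends to infinity
slowly enough, we can therefore choose a sample with
\[
\Tr(z'xx^*)-\Tr(z''x^*x)\ge\kappa/3+(\kappa/12)\|x\|_4^4+R\,D(x).
\]
As $x=xp_0$, we have $\|x\|_2\le\|x\|_4$. Hence $\|x\|_4$ is bounded and
$D(x)=o(1)$. Placed in the $(1,2)$ corner, these samples define
$x\in L^2(\cl Q)$ with $\Tr(zxx^*)\ne\Tr(zx^*x)$. This is impossible since $z$ is
central.
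\end{proof}

\section{A variational problem}\label{sec4}

\indent

Fix the parameters
\[
\beta=10^{-3},\qquad\lambda=10^{-9},\qquad\alpha=(\theta+1/n)^{1/4}=o(1).
\]
Let $G(t)=2\log((1+t)/2)+1-t$ for $t\ge0$. This function is strictly concave,
has maximum $G(1)=0$, and satisfies $|G'|\le1$. For $x,p\in K$ define
\begin{gather}
E_0(x)=\tfrac12D(x)+\beta\Tr(W(x)),\qquad\Gamma(x)=\tr(G(\rho(x^2))),\qquad
E=E_0+\alpha\Gamma,\label{eq4.1}\\
m(p)=\inf_{q\in K}\bigl(E(q)+\tfrac\lambda2\|q-p\|_2^2\bigr),\qquad
J(p)=2m(p)-E(p).\label{eq4.2}
\end{gather}
We will maximize $J$. The reason for this choice is that a second derivative
$a>-\lambda$ of $E$ corresponds to the second derivative
$a(\lambda-a)/(\lambda+a)$ of $J$, so that values $0<a<\lambda$ cannot occur at a
maximum. The term $\Gamma$ keeps $\rho(p^2)$ close to $1$.

We have $|\Gamma(x)-\Gamma(y)|\le\|x^2-y^2\|_1$. In particular $m$ is finite, and
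on $K$ the functions $\Gamma$ and $m$ are Lipschitz for $\|\cdot\|_1$, with
constants $12$ and $12\lambda$. With $\nu_x=G'(\rho(x^2))\otimes1$, the gradient
of $E$ is
\begin{equation}\label{eq4.3}
\nabla E(x)=(1-T)x+\beta W'(x)+\alpha(\nu_xx+x\nu_x)\in\cl M\cap L^1(\cl M).
\end{equation}
The map $x\mapsto\nu_xx$ is Lipschitz for $\|\cdot\|_2$, with an absolute constant.
To see this, arrange the entries $x_{ij}$ in a single row $X$, so that
$XX^*=\rho(x^2)$, and apply the Lipschitz function $tG'(t^2)$ to
$\left(\begin{smallmatrix}0&X\\ X^*&0\end{smallmatrix}\right)$. Thus $\nabla\Gamma$
and $\nabla E$ are $C$-Lipschitz for $\|\cdot\|_2$ on $K$.

\begin{lem}\label{lem4.1}
The function $J$ is bounded above. If $J(p)\ge\sup J-\alpha^2$, then
\begin{equation}\label{eq4.4}
E_0(p)=o(1),\qquad\|\rho(p^2)-1\|_1=o(1).
\end{equation}
\end{lem}

\begin{proof}
Let $p\in K$ and $y=T(p)$, so that $D(y)\le\theta\|p\|_2^2$. By
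Lemma~\ref{lem2.1} (iii), there is a $t\in[1/3,2/3]$ for which
$f=1_{(t,\infty)}(y)$ satisfies $D(f)\le6\alpha^2\|p\|_2^2$. The function
$d(s)=\dist(s,\{0,1\})$ satisfies $d^2\le8W$ and $|s-1_{(t,\infty)}(s)|\le2d(s)$.
Hence
\[
\|f-p\|_2\le2\|d(p)\|_2+3\|y-p\|_2\le6(E_0(p)/\beta)^{1/2}.
\]
Take $q=f$ in (\ref{eq4.2}) and use
$|\Gamma(f)-\Gamma(p)|\le\|f-p\|_2(2\|p\|_2+\|f-p\|_2)$. This gives
\[
m(p)\le\alpha\Gamma(p)+2\lambda\|f-p\|_2^2+C\alpha^2\|p\|_2^2
\le\alpha\Gamma(p)+\tfrac14E_0(p)+C\alpha^2\|p\|_2^2.
\]
Since $s\le C-2G(s)$, we have $\|p\|_2^2\le C-2\Gamma(p)$, and so
\begin{equation}\label{eq4.5}
J(p)\le-\tfrac12E_0(p)+\tfrac12\alpha\Gamma(p)+C\alpha^2.
\end{equation}
On the other hand $E(p_0)\le\theta$, and
$E(q)\ge-\alpha\|q-p_0\|_2(2+\|q-p_0\|_2)$ for $q\in K$. Thus
$J(p_0)\ge-C\alpha^2$. If $J(p)\ge\sup J-\alpha^2$, then (\ref{eq4.5}) gives
$E_0(p)\le C\alpha^2$ and $-\Gamma(p)\le C\alpha$. For each $\kappa>0$ there is a
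constant $C_\kappa$ with $|s-1|\le\kappa-C_\kappa G(s)$, and (\ref{eq4.4})
follows.
\end{proof}

For $0<\gamma\le\alpha^2$, call $p\in K$ \emph{$\gamma$-optimal} if
$J(p)\ge\sup J-\gamma$ and $p$ is a $\gamma$-minimizer of $-J$. Such elements
exist by Ekeland's principle. Let $Q(p)$ be the set of $\alpha$-minimizers of
$q\mapsto E(q)+\frac\lambda2\|q-p\|_2^2$. The next lemma replaces the trace
estimates just obtained by estimates in operator norm.

\begin{lem}\label{lem4.2}
If $p$ is $\gamma$-optimal and $q\in Q(p)$, then $\|p\|,\|q\|\le2$, both $p$ and
$q$ lie in $\cl C$, and $\sigma(p)=\sigma(q)$ is a projection.
\end{lem}

\begin{proof}
The Lipschitz bounds for $m$ and $\Gamma$ show that $p$ is a $25\lambda$-minimizer
of $E_0$. They also show that $q$ is a $13\alpha$-minimizer of the function in
Lemma~\ref{lem2.3} with $S=T$, $V(t)=\beta W(t)+\lambda t^2/2$ and $h=\lambda p$.
Hence $\|p\|,\|q\|\le2$ and, in operator norm,
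\begin{equation}\label{eq4.6}
(1-T)q+\beta W'(q)=\lambda(p-q)+o(1).
\end{equation}

We need a similar equation for $p$. Let $z=z^*\in\cl M\cap L^1(\cl M)$. For small
$t>0$, choose $q_t$ which attains the infimum $m(p+tz)$ to within $t^2$ and is a
$t$-minimizer for that problem. Then $q_t\in Q(p)$ when $t$ is small, and
\[
m(p+tz)\ge m(p)+\lambda t\langle p-q_t,z\rangle-t^2.
\]
Since $J(p+tz)-J(p)\le\gamma t\|z\|_1$, letting $t\to0$ gives
\[
\inf_{q\in Q(p)}\langle2\lambda(p-q)-\nabla E(p),z\rangle\le\gamma\|z\|_1.
\]
By the Hahn--Banach theorem, the weak$^*$ closed convex hull of $Q(p)$ contains an
element $\bar q$ with $\|2\lambda(p-\bar q)-\nabla E(p)\|\le\gamma$. Thus
\begin{equation}\label{eq4.7}
(1-T)p+\beta W'(p)=2\lambda(p-\bar q)+o(1).
\end{equation}

The seminorm $\kappa(x)=\|[\ell(x),T]\|$ is weak$^*$ lower semicontinuous. For
$\|x\|\le2$ it satisfies $\kappa(W'(x))\le37\kappa(x)$, and $\kappa(T(x))=o(1)$ by
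(\ref{eq3.6}). If $\kappa_0$ is its supremum on $\{p\}\cup Q(p)$, then
(\ref{eq4.6}) and (\ref{eq4.7}) give $\kappa_0\le(37\beta+4\lambda)\kappa_0+o(1)$.
Hence $p,q,\bar q\in\cl C$, and
\begin{equation}\label{eq4.8}
\beta W'(\sigma(q))=\lambda\sigma(p-q),\qquad
\beta W'(\sigma(p))=2\lambda\sigma(p-\bar q).
\end{equation}

Let $t$ be in the spectrum of $\sigma(p)$. Then $\beta|W'(t)|\le8\lambda$. Apply
(\ref{eq2.6}) to $p$, with $s=-t$ and the projections of Lemma~\ref{lem2.2} (ii).
We obtain $\beta W(t)\le116\lambda$. Therefore the largest distance $\delta$ from
a point of this spectrum to $\{0,1\}$ is at most $1/10$, and consequently
$\|W'(\sigma(p))\|\ge\delta/2$.

Now let $t$ be in the spectrum of $\sigma(q)$. By (\ref{eq4.8}), the number
$t'=t+\beta W'(t)/\lambda$ is in the spectrum of $\sigma(p)$. Applied to $q$,
(\ref{eq2.6}) says that $\beta W(u)+\frac\lambda2(u-t')^2$ is minimized on
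$[t-4,t+4]$ at $u=t$. Comparison with $u=0$ and $u=1$ gives $|t-t'|\le\delta$.
Thus $\|\sigma(p-q)\|\le\delta$ for every choice of $q\in Q(p)$. The seminorm
$\|\ell(x)T\|$ is weak$^*$ lower semicontinuous, so
$\|\sigma(p-\bar q)\|\le\delta$ as well. The second equation in (\ref{eq4.8}) now
gives $\beta\delta/2\le2\lambda\delta$, and so $\delta=0$.
\end{proof}

For $p\in K$, introduce the self-adjoint operator
\begin{equation}\label{eq4.9}
A_r(p)=1-T+\beta r(\varphi(p))+\alpha(\ell(\nu_p)+r(\nu_p))
\end{equation}
on $L^2(\cl M)$. Note that $A_r(p)p=\nabla E(p)$. We come now to the purpose of
this section.

\begin{pro}\label{pro4.3}
Fix $n$, and let $p_k$ be $\gamma_k$-optimal, where $\gamma_k\to0$ as $k\to\infty$.
Write $A_k=A_r(p_k)$. Then
\begin{itemize}
\item[\rm (i)] $\lim_k\|A_kp_k\|_2=0$;
\item[\rm (ii)] if $z_k=p_ky_kp_k$ with $y_k\in\cl M$ and $\|y_k\|\le1$, then
\begin{equation}\label{eq4.10}
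\limsup_k\,\langle(A_k-\lambda^{-2}A_k^3)z_k,z_k\rangle\le0.
\end{equation}
\end{itemize}
\end{pro}

\begin{proof}
We drop the index $k$; no constant below depends on it. Choose $q\in Q(p)$ which
attains $m(p)$ to within $\gamma$. For $x,x+z\in K$, expanding
$\Tr(W(x))=\frac12\|x^2-x\|_2^2$ gives
\[
\Tr\bigl(W(x+z)-W(x)-W'(x)z\bigr)=\Tr((x^2-x)z^2)+\tfrac12\|xz+zx-z+z^2\|_2^2.
\]
It follows that
\[
E(x+z)-E(x)-\langle\nabla E(x),z\rangle\ge
\bigl\langle\bigl(\tfrac12(1-T)+\beta\ell(x^2-x)-C\alpha\bigr)z,z\bigr\rangle.
\]
If $x$ is $p$ or $q$, then by Lemma~\ref{lem4.2} the operator on the right
vanishes on $e\cl H$ and is positive on $(1-e)\cl H$. So it is at least
$-\lambda/4$ whenever $x$ is within $\lambda$ of $p$ or $q$ in operator norm.
Completing the square, we obtain for such $x$ and all $a\in K$
\begin{equation}\label{eq4.11}
m(a)\ge E(x)+\tfrac\lambda2\|x-a\|_2^2-\lambda^{-1}\|\nabla E(x)+\lambda(x-a)\|_2^2.
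\end{equation}

(i) Put $g_1=\nabla E(q)+\lambda(q-p)$ and $g_2=2\lambda(p-q)-\nabla E(p)$. Both
have operator norm at most $C$, so small fixed multiples of them may be added to
$p$ or $q$ without leaving $K$. Moving $q$ in the direction $-g_1$ shows that
$\|g_1\|_2^2\le C\gamma$. Then (\ref{eq4.11}), with $x=q$ and $a=p+z$, gives
\[
\gamma\ge J(p+z)-J(p)\ge\langle g_2,z\rangle-C\|z\|_2^2-C\gamma.
\]
Taking for $z$ a small multiple of $g_2$, we get $\|g_2\|_2^2\le C\gamma$.

Let $P(s,t)$ be the polynomial $(W'(s)-W'(t))/(s-t)$, and put
\[
B=1-T+\beta P(\ell(p),r(q))-\lambda.
\]
Then
\[
-g_1-g_2=\nabla E(p)-\nabla E(q)-\lambda(p-q)
=B(p-q)+\alpha(\nabla\Gamma(p)-\nabla\Gamma(q)).
\]
By Lemma~\ref{lem4.2}, $B$ commutes with $e$ and its spectrum on $e\cl H$ lies in
$\{-\lambda,\beta-\lambda\}$. On $(1-e)\cl H$ we have $B\ge1/2$, because
$P\ge-1/2$. Hence $\|B(p-q)\|_2\ge\frac\lambda2\|p-q\|_2$. As $\nabla\Gamma$ is
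Lipschitz and $\alpha=o(1)$, we conclude that $\|p-q\|_2^2\le C\gamma$. Therefore
\begin{equation}\label{eq4.12}
\|\nabla E(p)\|_2^2\le C\gamma.
\end{equation}

(ii) A unitary from $\ell^2\oplus\ell^2$ onto $\ell^2$ identifies $M_2(\cl M)$ with
$\cl M$, preserving $T$, $\Tr$ and $\rho$. So $J$ has the same supremum over
$M_2(\cl M)$. The proof of (\ref{eq4.11}) applies there to any $x$ within
$\lambda$ of $p\oplus0$. Write $A=A_r(p)$, $z=pyp$, $z_1=z+\lambda^{-1}Az$, and for
small $t>0$ let
\[
x=\begin{pmatrix}p&tz^*\\ tz&0\end{pmatrix},\qquad
a=\begin{pmatrix}p&tz_1^*\\ tz_1&0\end{pmatrix}.
\]
The elements $p$, $z$ and $z_1$ are bounded by $C$ in both $\|\cdot\|$ and
$\|\cdot\|_2$. We have $\rho(x^2)=\rho(p^2)+t^2\rho(z^*z+zz^*)$ and
$z^*z+zz^*\le8p^2$. Since $G'(s)=2(1+s)^{-1}-1$, this gives
$\|\nu_x-\nu_{p\oplus0}\|\le Ct^2$. Hence, in $\|\cdot\|_2$,
\[
\nabla E(x)=\begin{pmatrix}\nabla E(p)&t(Az)^*\\ tAz&0\end{pmatrix}+O(t^2).
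\]
It follows that $E(x)=E(p)+t^2\langle Az,z\rangle+O(t^3)$ and, by (\ref{eq4.12}),
that $\|\nabla E(x)+\lambda(x-a)\|_2^2\le C(\gamma+t^4)$. For $a$, we expand $E_0$
and use the concavity of $\tr(G(\cdot))$ to obtain
\[
E(a)\le E(p)+t^2\langle Az_1,z_1\rangle+Ct^3.
\]
Substitution in (\ref{eq4.11}) yields
\begin{align*}
J(a)&\ge E(p)+t^2\bigl(2\langle Az,z\rangle+2\lambda^{-1}\|Az\|_2^2
-\langle Az_1,z_1\rangle\bigr)-C(\gamma+t^3)\\
&=E(p)+t^2\langle(A-\lambda^{-2}A^3)z,z\rangle-C(\gamma+t^3).
\end{align*}
However $J(a)\le J(p)+\gamma\le E(p)+\gamma$, because $m\le E$. Let $k\to\infty$
and then $t\to0$.
\end{proof}

\section{Subalgebras of the ultrapower}\label{sec5}

\indent

For each $n$ choose a sequence $(p_k)$ as in Proposition~\ref{pro4.3}, and let
$\omega$ be a free ultrafilter in the variable $k$. Let $\cl I$ be the ideal of
bounded sequences in $\cl M$ which are also bounded in $\|\cdot\|_1$. Modulo null
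vectors it is a Hilbert algebra for the inner product
$\lim_\omega\Tr(y_k^*x_k)$, and we let $\widetilde{\cl M}$ be the associated
semifinite von Neumann algebra. Every bounded sequence in $\cl M$ defines an
element of $\widetilde{\cl M}$ by left multiplication. If $f=(f_k)$ is a sequence
of projections of bounded trace, then $f\widetilde{\cl M}f$ is the tracial
ultraproduct $\prod_\omega f_k\cl Mf_k$. In particular
$p_0\widetilde{\cl M}p_0=\cl N^\omega$.

The space $L^2(\widetilde{\cl M})$ is the closure of $\cl I$ in the Hilbert space
ultrapower of $L^2(\cl M)$. It reduces $T$ and all left and right multiplications,
and $T$ is completely positive on it. Let $p,\nu\in\widetilde{\cl M}$ be defined by
$(p_k)$ and $(\nu_{p_k})$. As $t\downarrow0$, the truncations
$(p_k1_{\{|p_k|>t\}})\in\cl I$ converge in operator norm to $p$. They also converge
in $\|\cdot\|_2$ to the orthogonal projection of the vector $(p_k)$ onto
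$L^2(\widetilde{\cl M})$. Thus $p\in L^2(\widetilde{\cl M})$ is that projection.

On $L^2(\widetilde{\cl M})$, let $A_r$ be given by (\ref{eq4.9}) with these $p$
and $\nu$. Let $A_\ell$ be the same operator with $\ell(\varphi(p))$ in place of
$r(\varphi(p))$, and put
\begin{equation}\label{eq5.1}
A=\tfrac12(A_\ell+A_r)=\ell(h)+r(h)-T,\qquad
h=\tfrac12(1+\beta\varphi(p))+\alpha\nu.
\end{equation}
Proposition~\ref{pro4.3} (i) shows that $Ap=0$, that is,
\begin{equation}\label{eq5.2}
T(p)=hp+ph.
\end{equation}
Let $s$ be the support of $p$ and let $\cl H_0=sL^2(\widetilde{\cl M})s$.

\begin{lem}\label{lem5.1}
\begin{itemize}
\item[\rm (i)] $p\ge0$, and $\cl H_0$ is invariant under $T$, $A_\ell$ and $A_r$.
\item[\rm (ii)] On $\cl H_0$, neither $A_\ell$ nor $A_r$ has spectrum in
$(0,\lambda)$.
\item[\rm (iii)] Let $\Theta=(\ell(p)-r(p))(\ell(p)+r(p))^{-1}$, a self-adjoint
contraction on $\cl H_0$. Then $0\le\Theta A\Theta\le A$ on $\cl H_0$.
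\end{itemize}
\end{lem}

\begin{proof}
(i) Write $p=p_+-p_-$. Then
$\langle(1-T)p,p_-\rangle=-\langle T(p_+),p_-\rangle-D(p_-)\le0$, and $\varphi\ge1$
on the negative axis. Thus
\[
0=\langle Ap,p_-\rangle\le-(\beta-2\alpha)\|p_-\|_2^2,
\]
and $p\ge0$. By (\ref{eq5.2}), $(1-s)T(p)(1-s)=0$, so the positive element $T(p)$
lies in $\cl H_0$. The elements $x$ with $0\le x\le p$ span a dense subspace of
$\cl H_0$, which is therefore invariant under $T$. Also $(1-s)hp=0$, so $h$ and
$\nu$ commute with $s$.

(ii) The vectors $pyp$ with $y\in\cl I$ are dense in $\cl H_0$, so (\ref{eq4.10})
gives $A_r\le\lambda^{-2}A_r^3$ there. The adjoint operation carries $A_r$ to
$A_\ell$.

(iii) For $y\in s\widetilde{\cl M}s$, consider the positive matrices
\[
Y_1=\begin{pmatrix}p&py^*\\ yp&ypy^*\end{pmatrix},\qquad
Y_2=\begin{pmatrix}y^*py&-y^*p\\ -py&p\end{pmatrix}.
\]
By complete positivity, symmetry and (\ref{eq5.2}),
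\begin{align*}
0\le\langle T(Y_1),Y_2\rangle
&=\langle T(p),y^*py+ypy^*\rangle-2\operatorname{Re}\langle T(yp),py\rangle\\
&=2\operatorname{Re}\langle A(yp),py\rangle.
\end{align*}
If $z=py+yp$, then $\Theta z=py-yp$, and this inequality says that
$\langle A\Theta z,\Theta z\rangle\le\langle Az,z\rangle$. Such $z$ are dense in
$\cl H_0$, so $\Theta A\Theta\le A$. Iteration gives $\Theta^jA\Theta^j\le A$. As
$\pm1$ are not eigenvalues of $\Theta$, its powers tend strongly to $0$, and so
$A\ge0$.
\end{proof}

The next theorem is the point at which approximate information becomes exact.

\begin{thm}\label{thm5.2}
On $\cl H_0$, the spectrum of $A$ lies in $\{0\}\cup[\beta/4,\infty)$, and every
element of $\ker A$ commutes with $p$. The projection $\Pi$ of $\cl H_0$ onto this
kernel satisfies
\begin{equation}\label{eq5.3}
\|\Pi-T\ell(p)r(p)\|=o(1).
\end{equation}
\end{thm}

\begin{proof}
All operators are restricted to $\cl H_0$. Put $X=\ell(p)$, $Y=r(p)$ and
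\[
\Lambda=\tfrac\beta2(X+Y)(2X+2Y-3).
\]
Since $\varphi(X)-\varphi(Y)=(X-Y)(2X+2Y-3)$, we have
\begin{equation}\label{eq5.4}
A_\ell=A+\Lambda\Theta,\qquad A_r=A-\Lambda\Theta.
\end{equation}
The conclusions of Lemma~\ref{lem4.2} are norm estimates which are uniform in $k$.
So, on the ultraproduct along $\cl U$ of the spaces $\cl H_0$, the operator $T$ is
a projection commuting with $X$ and $Y$, and $TX$ and $TY$ are projections. This
ultraproduct splits into five reducing subspaces, as follows.
\[
\begin{array}{l|ccc}
&A_\ell&A_r&\Lambda\\ \hline
T=1,\ X=1,\ Y=1&0&0&\beta\\
T=1,\ X=1,\ Y=0&0&\beta&-\beta/2\\
T=1,\ X=0,\ Y=1&\beta&0&-\beta/2\\
T=1,\ X=0,\ Y=0&\beta&\beta&0\\
T=0&\ge1/2&\ge1/2&\|\Lambda\|\le10\beta
\end{array}
\]
For the moment let $\Pi$ denote the spectral projection of $A$ for $[0,\beta/4]$,
and put
\[
\eta=\|A\Pi\|,\qquad\xi=\|\Theta\Pi\|.
\]
The table shows that (\ref{eq5.3}) holds, that $\eta=o(1)$, and that
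$\|\Pi(\Lambda-\beta)\|=o(1)$. It remains to prove that $\eta=\xi=0$.

By the table and Lemma~\ref{lem5.1} (ii), $A_\ell$ and $A_r$ have no spectrum in
$(0,\beta/2)$. Let $\psi\ge0$ be a continuous function which vanishes on
$(-\infty,0]$ and equals $1/t$ on $[\beta/2,\infty)$. For $i\in\{\ell,r\}$ put
$R_i=\psi(A_i)$. Then $A_i\le A_iR_iA_i$, and the table gives
\begin{equation}\label{eq5.5}
\Lambda(R_\ell+R_r)\Lambda\le\tfrac12A+o(1).
\end{equation}

Let $z$ be a unit vector in the range of $\Pi$, and let $\zeta=\Theta z$. Then
$\|\zeta\|\le\xi$, and $\langle A\zeta,\zeta\rangle\le\eta$ by
Lemma~\ref{lem5.1} (iii). From (\ref{eq5.4}),
\[
\langle A_iz,z\rangle\le\|R_i^{1/2}(Az\pm\Lambda\zeta)\|^2
\le b_i:=2\|R_i^{1/2}\Lambda\zeta\|^2+C\eta^2,
\]
while (\ref{eq5.5}) gives
\begin{equation}\label{eq5.6}
b_\ell+b_r\le\eta+o(1)(\eta+\xi^2).
\end{equation}
Now $2\langle Az,z\rangle\le b_\ell+b_r$. Taking the supremum over $z$, we get
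$2\eta\le\eta+o(1)(\eta+\xi^2)$, and so
\begin{equation}\label{eq5.7}
\eta\le o(1)\xi^2.
\end{equation}
Since $A\ge0$, (\ref{eq5.4}) also gives
$|\langle\Lambda\Theta z,z\rangle|\le\max(b_\ell,b_r)\le o(1)\xi^2$. The operator
$\Lambda\Theta$ is self-adjoint and $\xi\le1$, so
\[
\beta\|\Pi\Theta\Pi\|\le\|\Pi\Lambda\Theta\Pi\|+\|\Pi(\Lambda-\beta)\|\xi\le o(1)\xi.
\]
Finally, $\langle A\zeta,\zeta\rangle\le\eta$ implies that
$\|(1-\Pi)\Theta\Pi\|^2\le4\eta/\beta\le o(1)\xi^2$. Together these give
$\xi\le o(1)\xi$. Hence $\xi=0$ for $\cl U$-almost all $n$, and then $\eta=0$ by
(\ref{eq5.7}).
\end{proof}

To return from the ultrapower to $\cl N$, we must keep track of how maps are
represented. Call a map on $\prod_\omega f_k\cl Mf_k$ \emph{liftable} if it is a
$\|\cdot\|_{\infty,2}$-limit of positive multiples of maps $(S_k)_\omega$, where
each $S_k$ is symmetric on $f_k\cl Mf_k$. Liftability is preserved by sums, by
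$\|\cdot\|_{\infty,2}$-limits, and by passing from $S$ to
$x\mapsto w^*S(wxw^*)w$, where $w\in\widetilde{\cl M}$ may connect two different
corners of this type.

\begin{pro}\label{pro5.3}
There is a liftable trace preserving conditional expectation $\Psi$ on
$\cl N^\omega$ with $\|\Psi-T^\omega\|_{\infty,2}=o(1)$.
\end{pro}

\begin{proof}
By (\ref{eq5.1}) and the Trotter formula, $\exp(-tA)$ is completely positive. The
same formula, applied for each $k$, shows that it is induced by a multiple of a
sequence of symmetric maps on $\cl M$. By Theorem~\ref{thm5.2},
$\exp(-tA)\to\Pi$ in norm on $\cl H_0$ as $t\to\infty$.

The algebra $\cl D=\{p\}'\cap s\widetilde{\cl M}s$ has the faithful normal finite
trace $y\mapsto\Tr(p^2y)$. The map $y\mapsto yp$ identifies $L^2(\cl D)$ with the
space of vectors in $\cl H_0$ which commute with $p$, and it preserves positivity
of matrices in both directions. This space contains $\ker A$. So $\Pi$ becomes a
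completely positive orthogonal projection on $L^2(\cl D)$ which fixes $1$. It is
therefore the expectation onto a subalgebra $\cl P_0\subseteq\cl D$, and $\ker A$
is the closure of $\cl P_0p$.

Choose $t_0\in(1/3,2/3)$ which is not an eigenvalue of $p$. Then
$f=1_{(t_0,\infty)}(p)$ is represented by $f_k=1_{(t_0,\infty)}(p_k)$. Put
\[
\cl F=f\widetilde{\cl M}f,\qquad\cl P=\cl P_0f\subseteq\cl F,\qquad a=p^{-1/2}f.
\]
Let $c$ be the bounded positive central element of $\cl P_0$ such that
$\Tr(fy)=\Tr(p^2cy)$ for $y\in\cl P_0$. Then $cf$ has support $f$. If $x\in\cl F$
and $\bb E_{\cl P}(x)=yf$ with $y\in\cl P_0$, taking inner products with $\cl P_0p$
shows that $\Pi(axa)=cyp$. Hence $a\Pi(axa)a=c\,\bb E_{\cl P}(x)$, and
$c\,\bb E_{\cl P}$ is liftable. Using $w=(c+t)^{-1/4}f$, so is
$c(c+t)^{-1}\bb E_{\cl P}$. Letting $t\downarrow0$, we see that $\bb E_{\cl P}$ is
liftable.

Since $|a^2-1|\le3|p-1|$, (\ref{eq5.3}) gives $\|\ell(a^2-1)\Pi\|=o(1)$. The space
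$L^2(\cl P)$ is the closure of $a^2\ker A$, so the projection onto it is within
$o(1)$ of $\Pi$. Since $|f-p|\le3|p^2-p|$, (\ref{eq5.3}) also gives
$\|\Pi-T\ell(f)r(f)\|=o(1)$. Therefore
\begin{equation}\label{eq5.8}
\|\bb E_{\cl P}(x)-T(x)\|_2\le o(1)\|x\|_2,\qquad x\in\cl F.
\end{equation}

We now move $\cl P$ into $\cl N^\omega$. By Lemma~\ref{lem4.1},
$\|f_k-p_k\|_2=o(1)$, and the $f_k$ satisfy the hypotheses of Lemma~\ref{lem3.2}
uniformly in $k$. Thus $\Tr(f)=1+o(1)$, and there is a partial isometry
$w\in f\widetilde{\cl M}p_0$ with $\Tr(w^*w)=1-o(1)$ and $D(w)=o(1)$.
Lemma~\ref{lem2.4}, with $j$ tending slowly to infinity, gives projections
$g_1\in\cl P$ and $g_2\in\cl P'\cap\cl F$ such that $g=g_1g_2\precsim ww^*$ and
$\Tr(f-g)=o(1)$. As $\cl F$ is finite, there is a partial isometry $u\in\cl F$
which is the identity on $g\wedge ww^*$ and satisfies $uu^*=g$, $u^*u\le ww^*$.
Put $v=uw$. Then $vv^*=g$, $v^*v\le p_0$ and $\|v-w\|_2=o(1)$.

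Let $\bb E_1$ be the expectation of $g\cl Fg$ onto its subalgebra $g\cl Pg$, and
let $b=\bb E_{\cl P}(g_2)$, a central element of $\cl P$ whose support dominates
$g_2$. Pairing with $g\cl Pg$ shows that
\begin{equation}\label{eq5.9}
b\,\bb E_1(x)=g\bb E_{\cl P}(x)g,\qquad x\in g\cl Fg.
\end{equation}
Removing $b$ as we removed $c$ above, we find that $\bb E_1$ is liftable. Hence
\[
\Psi(x)=v^*\bb E_1(vxv^*)v+(p_0-v^*v)x(p_0-v^*v)
\]
is a liftable trace preserving conditional expectation on $\cl N^\omega$. Let
$\|x\|\le1$. We have $\|b-f\|_2=o(1)$ and $D(v)=o(1)$. So (\ref{eq5.9}),
(\ref{eq5.8}) and Lemma~\ref{lem2.1} (i) show that
\[
\bb E_1(vxv^*),\qquad\bb E_{\cl P}(vxv^*),\qquad T(vxv^*),\qquad vT(x)v^*
\]
differ by $o(1)$ in $\|\cdot\|_2$, uniformly in $x$. As $\Tr(p_0-v^*v)=o(1)$, the
proof is complete.
\end{proof}

\section{The main results}\label{sec6}

\indent

The preceding sections show that a small defect can be made arbitrarily small by
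a perturbation whose size depends only on the original defect. We record this
first, and then obtain the main theorem by iteration.

\begin{pro}\label{pro6.1}
For each $\delta>0$ there is an $\vp(\delta)>0$ with the following property. If
$\Phi$ is a symmetric map on a tracial algebra $\cl N$ with
$\dft(\Phi)\le\vp(\delta)$, then for every $\vp'>0$ there is a symmetric map
$\Phi'$ on $\cl N$ with $\dft(\Phi')\le\vp'$ and
$\|\Phi'-\Phi\|_{\infty,2}\le\delta$.
\end{pro}

\begin{proof}
Otherwise there are counterexamples $(\cl N_n,\Phi_n,\vp_n')$ with
$\dft(\Phi_n)\to0$. By Propositions~\ref{pro3.1} and \ref{pro5.3}, for some $n$
there is a liftable expectation $\Psi$ on $\cl N_n^\omega$ with
$\|\Psi-\Phi_n^\omega\|_{\infty,2}\le\delta/2$. Given $\kappa>0$, choose a multiple
$(S_k)$ of a sequence of symmetric maps with
$\|(S_k)_\omega-\Psi\|_{\infty,2}\le\kappa$. Put
\[
d_k=\max(1,S_k(1))^{-1/2},\qquad S_k'(x)=d_kS_k(d_kxd_k)d_k.
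\]
The maps $S_k'$ are symmetric, and $\lim_\omega\|1-d_k\|_2\le\kappa$. Hence
$\|(S_k')_\omega-\Psi\|_{\infty,2}\le5\kappa$. The $\|\cdot\|_{\infty,2}$-norm of
an ultraproduct of maps is the limit of their norms, so
\[
\lim_\omega\dft(S_k')\le20\kappa,\qquad
\lim_\omega\|S_k'-\Phi_n\|_{\infty,2}\le\delta/2+5\kappa.
\]
For small $\kappa$ this contradicts the choice of $(\Phi_n,\vp_n')$.
\end{proof}

\begin{thm}\label{thm6.2}
There is a function $\delta\colon[0,2]\to[0,2]$ with $\lim_{t\to0}\delta(t)=0$ such
that, for every tracial algebra $\cl N$ and every unital trace preserving
completely positive map $\Phi$ on $\cl N$,
\begin{equation}\label{eq6.1}
\|\Phi^2-\Phi\|_{\infty,2}/3\le\inf_{\cl P\subseteq\cl N}\|\Phi-\bb E_{\cl P}\|_{\infty,2}
\le\delta\bigl(\|\Phi^2-\Phi\|_{\infty,2}\bigr).
\end{equation}
\end{thm}

\begin{proof}
The first inequality follows from the identity
\[
\Phi^2-\Phi=\Phi(\Phi-\bb E_{\cl P})+(\Phi-\bb E_{\cl P})\bb E_{\cl P}-(\Phi-\bb E_{\cl P}).
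\]

For the second, suppose that $\|\Phi_n^2-\Phi_n\|_{\infty,2}\to0$. Any ultraproduct
of these maps is an idempotent contraction on the $L^2$-space of the tracial
ultraproduct, and so is an orthogonal projection. Thus
$\|\Phi_n^*\Phi_n-\Phi_n\|_{\infty,2}\to0$, where $\Phi_n^*$ is the trace adjoint.
Since $\Phi_n^*\Phi_n$ is symmetric, it suffices to treat symmetric maps.

Let $\kappa>0$, put $\vp_j=\min(\vp(2^{-j}\kappa),2^{-j})$, and let $\Psi_1$ be
symmetric with $\dft(\Psi_1)\le\vp_1$. Proposition~\ref{pro6.1} gives symmetric
maps $\Psi_j$ on the same algebra with
\[
\dft(\Psi_j)\le\vp_j,\qquad\|\Psi_{j+1}-\Psi_j\|_{\infty,2}\le2^{-j}\kappa.
\]
The unit ball is complete for $\|\cdot\|_2$, so these maps converge in
$\|\cdot\|_{\infty,2}$. The limit is a unital trace preserving completely positive
idempotent. It is thus an expectation $\bb E_{\cl P}$, and
$\|\Psi_1-\bb E_{\cl P}\|_{\infty,2}\le\kappa$.
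\end{proof}

We turn to the consequences for a tracial ultraproduct
$\cl R=\prod_\omega\cl N_n$, where $\omega$ is a free ultrafilter on $\bb N$. A
subalgebra $\cl B\subseteq\cl R$ has \emph{weak spectral gap} if, for each
$\kappa>0$, there are a finite set $F$ of unitaries in $\cl B$ and an $\vp>0$ such
that all contractions $x\in\cl R$ satisfy
\begin{equation}\label{eq6.2}
\max_{u\in F}\|ux-xu\|_2\le\vp\quad\Longrightarrow\quad
\|x-\bb E_{\cl B'\cap\cl R}(x)\|_2\le\kappa.
\end{equation}
This holds whenever $\cl B$ is generated by a unitary representation of a group
with property (T), or is a factor with property (T), \cite{CJ}. For matrix
algebras and a finite set of unitaries with spectral gap, the internality in
part (ii) below is the theorem of \cite{ALT}.

\begin{thm}\label{thm6.3}
Let $\cl R=\prod_\omega\cl N_n$, where the $\cl N_n$ are arbitrary tracial algebras.
\begin{itemize}
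\item[\rm (i)] A subalgebra $\cl Q\subseteq\cl R$ is internal if and only if
$\bb E_{\cl Q}=(\Phi_n)_\omega$ for some unital trace preserving completely positive
maps $\Phi_n$ on $\cl N_n$.
\item[\rm (ii)] If $\cl B\subseteq\cl R$ has weak spectral gap, then $\cl B'\cap\cl R$
is internal. The converse holds when $\cl B$ has separable predual.
\end{itemize}
\end{thm}

\begin{proof}
(i) The expectation onto $\prod_\omega\cl P_n$ is $(\bb E_{\cl P_n})_\omega$.
Conversely, if $\bb E_{\cl Q}=(\Phi_n)_\omega$ then
$\lim_\omega\|\Phi_n^2-\Phi_n\|_{\infty,2}=0$. Theorem~\ref{thm6.2} gives subalgebras
$\cl P_n$ with $\bb E_{\cl Q}=(\bb E_{\cl P_n})_\omega$.

(ii) Write $\bb E=\bb E_{\cl B'\cap\cl R}$. Given $\kappa$, take $F$ and $\vp$ from
(\ref{eq6.2}) and let
\[
\Psi(x)=\frac x2+\frac1{4|F|}\sum_{u\in F}(uxu^*+u^*xu).
\]
This is a positive contraction on $L^2(\cl R)$. For $\|x\|\le1$ and
$y=\Psi^j(x)$,
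\[
\sum_{u\in F}\|uy-yu\|_2^2=4|F|\langle(1-\Psi)y,y\rangle\le4|F|/j.
\]
Since $\bb E\Psi=\bb E$, we get $\|\Psi^j-\bb E\|_{\infty,2}\le\kappa$ for large $j$.
Unitaries lift to the $\cl N_n$. So, for each $i$, there are unital trace
preserving completely positive maps $\Phi_n^{(i)}$ with
$\|(\Phi_n^{(i)})_\omega-\bb E\|_{\infty,2}\le2^{-i}$. Choose $i(n)$ tending to
infinity along $\omega$ so slowly that
$\|\Phi_n^{(i(n))}-\Phi_n^{(i)}\|_{\infty,2}\le3\cdot2^{-i}$ for $i\le i(n)$. Then
$\bb E=(\Phi_n^{(i(n))})_\omega$, and (i) applies.

For the converse, let $\bb E=(\bb E_{\cl P_n})_\omega$ and suppose that, for some
$\kappa$, (\ref{eq6.2}) fails for all $F$ and $\vp$. Then there are contractions
$x^{(i)}$ which asymptotically commute with a countable generating set of
$\cl B$ and satisfy $\|x^{(i)}-\bb E(x^{(i)})\|_2>\kappa$. A diagonal sequence
defines $x\in\cl B'\cap\cl R$ with $\|x-\bb E(x)\|_2\ge\kappa$, which is absurd.
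\end{proof}

\begin{cor}\label{cor6.4}
Let $\cl B_1,\ldots,\cl B_{j+1}$ be mutually commuting subalgebras of
$\cl R=\prod_\omega\cl N_n$, the first $j$ of which have weak spectral gap. Then
there are mutually commuting subalgebras
$\cl Q_{1,n},\ldots,\cl Q_{j+1,n}\subseteq\cl N_n$ with
$\cl B_i\subseteq\prod_\omega\cl Q_{i,n}$. For $i\le j$, $\prod_\omega\cl Q_{i,n}$ is
the relative bicommutant of $\cl B_i$ in
$(\cl B_1\cup\dots\cup\cl B_{i-1})'\cap\cl R$.
\end{cor}

\begin{proof}
Write $\cl B_1'\cap\cl R=\prod_\omega\cl P_n$ and put $\cl Q_{1,n}=\cl P_n'\cap\cl N_n$.
The expectation of an element $x$ onto the relative commutant of a subalgebra is
the element of least $\|\cdot\|_2$-norm in the closed convex hull of the conjugates
of $x$ by unitaries of that subalgebra. This shows that the relative commutant of
$\prod_\omega\cl P_n$ is $\prod_\omega\cl Q_{1,n}$. It also shows that
$\cl B_2,\ldots,\cl B_j$ have weak spectral gap in $\prod_\omega\cl P_n$. We may now
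repeat the argument in this ultraproduct.
\end{proof}

Infinite families of full factors with distinct ultrapowers were constructed by
Peterson, \cite{Pe}, using free products. Our last result shows that tensor
powers of a free group factor already form such a family. It uses three known
facts about $\cl A=L(\bb F_\infty)$. The fundamental group of $\cl A$ is all of
$(0,\infty)$, \cite{Ra}. The ultrapower $\cl A^\omega$ is therefore not an
ultraproduct of matrix algebras, since those have trivial fundamental group,
\cite{AG}. Finally, $\cl A^{\overline\otimes k}$ does not contain $k+1$ mutually
commuting non-injective subfactors, \cite{OP}.

\begin{cor}\label{cor6.5}
If $j\ne k$ and $\omega,\omega'$ are free ultrafilters on $\bb N$, then
$(L(\bb F_\infty)^{\overline\otimes j})^\omega$ and
$(L(\bb F_\infty)^{\overline\otimes k})^{\omega'}$ are not isomorphic.
\end{cor}

\begin{proof}
Suppose that $j>k$ and identify the two ultrapowers. Let $\cl A_1,\ldots,\cl A_j$
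be the tensor factors of $\cl A^{\overline\otimes j}$. As $\cl A$ is full, there is a
finite set $F$ of unitaries with $\|x-\tr(x)\|_2^2\le C\sum_{u\in F}\|ux-xu\|_2^2$
on $\cl A$, \cite{Co}. This inequality passes to tensor products and then to
ultrapowers. So each $\cl A_i$ has weak spectral gap, and its relative commutant
is the ultrapower of the product of the remaining factors. Corollary~\ref{cor6.4}
gives commuting subalgebras $\cl Q_{i,n}\subseteq\cl A^{\overline\otimes k}$ with
$\prod_{\omega'}\cl Q_{i,n}=\cl A_i^\omega$ for $1\le i\le j$.

This ultraproduct is a factor, so for $\omega'$-almost all $n$ the algebra
$\cl Q_{i,n}$ has a minimal central projection $z_{i,n}$, with
$\lim_{\omega'}\tr(z_{i,n})=1$. For $\omega'$-almost all $n$, the factor
$\cl Q_{i,n}z_{i,n}$ is not a matrix algebra, by the second fact above. Nor is it
the hyperfinite type $II_1$ factor: separable subalgebras of an ultrapower of that
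factor have non-trivial relative commutant, whereas
$\cl A'\cap\cl A^\omega=\bb C1$. It is thus non-injective, \cite{Co}. For a suitable
$n$ the projection $z=z_{1,n}\cdots z_{j,n}$ is non-zero, and the algebras
$\cl Q_{i,n}z$ are $j$ commuting non-injective subfactors of
$z\cl A^{\overline\otimes k}z\cong\cl A^{\overline\otimes k}$. This contradicts
\cite{OP}.
\end{proof}

\end{document}
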